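# An Optimal Approximation for Ordered $k$-Median with Outliers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time $(3+\varepsilon)$-approximation for ordered $k$-median with outliers. It violates neither the facility budget nor the outlier budget. The best previous ratio was 127, and no ratio below 3 is possible unless P = NP. The same algorithm improves the best known ratios for three special or related cases: ordered $k$-median from $5+\varepsilon$ to $3+\varepsilon$, $k$-median with outliers from $6.994+\varepsilon$ to $3+\varepsilon$, and $k$-means with outliers from $53.002+\varepsilon$ to $9+\varepsilon$.

## 1. Introduction

An instance consists of facilities $F$, a set $C$ of $n$ clients, a rational metric $d$ on $F\cup C$, integers $k\ge1$ and $1\le m\le n$, and rational weights $w_1\ge\dots\ge w_m\ge0$ with $w_1>0$. Points may be co-located. Let $z=n-m$ be the number of outliers.

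For $S\subseteq F$, let $c_1\ge\dots\ge c_m$ be the $m$ smallest of the distances $d(j,S)$, $j\in C$. For a fixed integer $p\ge1$, we minimize
$$\mathrm{OBJ}(S)=\sum_{\ell=1}^m w_\ell\,c_\ell^{\,p}\qquad\text{subject to } |S|\le k .$$
The case $p=1$ is *ordered $k$-median with outliers*, also called robust ordered $k$-median [11].

**Theorem 1.** *For every fixed integer $p\ge1$ and fixed $\varepsilon>0$, this problem has a deterministic polynomial-time $(3^p+\varepsilon)$-approximation.*

The table compares this with the best previous polynomial-time ratios that we know of. In all rows, centers come from the given set $F$.

| Problem | Previous ratio | This paper |
|---|---|---|
| Ordered $k$-median with outliers | $127$, Deng and Zhang [11] | $3+\varepsilon$ (tight) |
| Ordered $k$-median ($m=n$) | $5+\varepsilon$, Chakrabarty and Swamy [7] | $3+\varepsilon$ (tight) |
| $k$-median with outliers ($w\equiv1$) | $6.994+\varepsilon$, Gupta, Moseley and Zhou [13] | $3+\varepsilon$ |
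| $k$-means with outliers ($w\equiv1$, $p=2$) | $53.002+\varepsilon$, Krishnaswamy, Li and Sandeep [18] | $9+\varepsilon$ |

The last two previous ratios are still listed as the best known in 2026 [16]. Recent advances on plain $k$-median [10, 5, 20] are stated for sum objectives without outliers.

**Tightness.** The factor $3^p$ is optimal by the standard hardness of $k$-supplier [14]. Given a set cover instance, let sets be facilities and elements be clients. Put a set at distance 1 from its elements and 3 from the other elements, and let all other distances be 2. With $m=n$ and $w=(1,0,\dots,0)$, the optimum is 1 if $k$ sets cover everything, and $3^p$ otherwise.

This settles the approximability of ordered $k$-median with outliers in the facility–client model of [11]. We do not claim tightness when $F=C$ or $w\equiv1$. We also do not treat the matroid, knapsack and fault-tolerant variants in [11].

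**Approach and credits.** The proof has three parts.

1. Section 2 replaces the ordered objective by a separable cost, following the proxy-cost approach of [2, 6, 7, 11]. It also rounds distances so that there are occasional gaps of a factor 2.

2. Section 3 finds a good solution with one extra facility. It uses the conflict graph of Jain and Vazirani [15] and penalties for outliers [8, 9]. From Ahmadian et al. [1] (see also [3]) we take the idea of changing the duals slowly while an independent set loses at most one element per step. Our new ingredient is a dual solution that is a Lipschitz function of *both* Lagrange multipliers, with a polynomial Lipschitz constant. We can then follow a curve along which the number of outliers is correct, as in the proof of the Hex theorem [12].

3. Section 4 removes the extra facility. Either the optimum can spare a facility, or it has a rigid structure that we can recover. Such dichotomies appear in [4, 10], and a related reduction in [19]. Our version handles outliers and arbitrary nondecreasing costs.

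The only external result used in the proof is that convex quadratic programs can be solved exactly in polynomial time [17].

To *guess* an object means to try all of its polynomially many values. Runs with wrong guesses may abort, and we keep the best output with at most $k$ facilities.

## 2. Reduction to a separable cost

A *$b$-ladder* is a sequence of rational radii $0=r_0<r_1<\dots<r_L$, where $r_L$ is at least the diameter of the metric. Its indices are called *levels*. They are split into *blocks* of at most $b$ consecutive levels, such that
$$r_s\ge 2r_{s'}\quad\text{whenever $s'$ lies in an earlier block than $s$.}\tag{1}$$

A *cost function* on the ladder is given by rationals $0=g_0\le\dots\le g_L$. For $x\in[0,r_L]$, put $g(x)=g_s$ for the least $s$ with $x\le r_s$. Put $d(j,\emptyset)=\infty$ and $g(\infty)=\infty$.

For $Z,O\subseteq F$, let $\mathrm{mix}(Z,O)$ be the sum of the $m$ smallest of the numbers
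$$\min\{\,g(d(j,Z)/3),\ g(d(j,O))\,\},\qquad j\in C.$$
Write $\mathrm{cost}(S)=\mathrm{mix}(S,\emptyset)$. Thus $\mathrm{cost}$ divides all distances by 3.

**Theorem 2.** *Fix $b$, and fix $\varepsilon\le1/2$ with $1/\varepsilon$ a positive integer. There is a deterministic polynomial-time algorithm that, given a $b$-ladder and a cost function, does the following. If some $O$ with $|O|\le k$ has $\mathrm{mix}(\emptyset,O)\le1$, it finds $S$ with $|S|\le k$ and $\mathrm{cost}(S)\le1+2\varepsilon$.*

*Proof of Theorem 1 from Theorem 2.* Let $o_1\ge\dots\ge o_m$ be the distances in an optimal solution, of value $\mathrm{OPT}$. If $o_1=0$, it suffices to open up to $k$ distinct facility locations with the most co-located clients. Otherwise guess $o_1$, and fix a large integer $q$.

*The ladder.* Let $r_1=o_1\,2^{-\lceil\log_2(qm)\rceil}$. For a shift $u\in\{0,\dots,q-1\}$, take the radii $0$ and
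$$r_1\,2^e(1+t/q)\qquad(e\ge0,\ 0\le t<q\text{ integers}),$$
omitting those with $e\equiv u\pmod q$ and $t\ge1$. Stop at the first radius that is at least the diameter. End a block after $0$ and after each $r_12^e$ with $e\equiv u$. This is a $q^2$-ladder.

Let $\bar x$ denote $x$ rounded up to the ladder. If $x>r_1$, then $\bar x\le(1+1/q)x$ for all shifts but one, and $\bar x\le2x$ for that one. If $x\le r_1$, then $\bar x\le r_1$, and $m w_1r_1^p\le \mathrm{OPT}/q$. By averaging, we can guess a shift with
$$\sum_\ell w_\ell\,\bar o_\ell^{\,p}\le\Big((1+1/q)^p+\frac{2^p+1}{q}\Big)\mathrm{OPT}.\tag{2}$$

*The cost function.* For $s<L$ let $\Delta_s=r_{s+1}^p-r_s^p$. Let $W(\mu)=\sum_{\ell\le\mu}w_\ell$, which is concave. For a nonincreasing $x\in[0,r_L]^m$, let $\mu_s(x)$ count the entries greater than $r_s$. Then
$$\sum_\ell w_\ell\,\bar x_\ell^{\,p}=\sum_s\Delta_sW(\mu_s(x)).\tag{3}$$

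Let $\hat\mu_s$ be $\mu_s(o)$ rounded up to the set $\{0\}\cup\{\min(m,\lfloor(1+1/q)^e\rfloor):e\ge0\}$. By concavity,
$$W(\hat\mu_s)\le(1+1/q)\,W(\mu_s(o)).\tag{4}$$
The sequence $\hat\mu$ is nonincreasing and vanishes once $r_s\ge o_1$. It has $O(q\log(qm))$ relevant positions and $O(q\log(qm))$ possible values per position. So there are $(qm)^{O(q)}$ such sequences, and we guess $\hat\mu$.

Let $\gamma_s=w_{\hat\mu_s+1}$, with $w_{m+1}=0$. Concavity gives
$$W(\mu)\le W(\hat\mu_s)+\gamma_s(\mu-\hat\mu_s)\quad(0\le\mu\le m),\qquad W(\hat\mu_s)\ge\gamma_s\hat\mu_s.\tag{5}$$
Define
$$U=\sum_s\Delta_s\gamma_s\hat\mu_s+\frac{w_1o_1^p}{q},\qquad g_s=\frac1U\sum_{s'<s}\Delta_{s'}\gamma_{s'}.$$
Then $U\sum_\ell g(x_\ell)=\sum_s\Delta_s\gamma_s\mu_s(x)$ for every $x$. In particular $\sum_\ell g(o_\ell)\le1$.

Apply Theorem 2 with accuracy $1/q$ to obtain $S$. Let $x$ list the $m$ smallest values of $d(j,S)/3$. By (3) and (5),
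$$3^{-p}\,\mathrm{OBJ}(S)\le\sum_s\Delta_s\big(W(\hat\mu_s)-\gamma_s\hat\mu_s\big)+\Big(1+\frac2q\Big)U\le\Big(1+\frac2q\Big)\Big(\sum_s\Delta_sW(\hat\mu_s)+\frac{\mathrm{OPT}}q\Big).$$
By (2)–(4), the right side is at most $(1+O_p(1/q))\,\mathrm{OPT}$. ∎

The rest of the paper proves Theorem 2. We may assume $g_L\le3$. Indeed, replacing each $g_s$ by $\min(g_s,3)$ preserves the hypothesis, and a solution of new cost at most 2 has the same original cost.

## 3. A solution with one extra facility

**Proposition 3.** *Given $Z\subseteq F$ and an integer $k'\ge0$, suppose some unknown $O'$ with $|O'|\le k'$ has $U':=\mathrm{mix}(Z,O')\le2$. Then in polynomial time we can find $S$ with $|S|\le k'+1$ and $\mathrm{cost}(Z\cup S)\le U'+\varepsilon$.*

Set
$$N=(|F|+n)(L+1),\qquad \eta=\frac{\varepsilon}{5N},\qquad K=\frac7\eta,\qquad \Lambda=(3KN^3)^b.$$
We use two multipliers: a facility price $\lambda\in[0,3]$ and an outlier penalty $\pi\in[0,7]$.

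### 3.1 Balls and duals

A *ball* of client $j$ at level $s$ is a pair $B=(j,s)$ with $d(j,Z)>3r_s$. It *contains* facility $i$, written $i\in B$, if $d(i,j)\le r_s$. With $g_{L+1}=\infty$, its weight is
$$\omega_B=\min(g_{s+1},\pi)-\min(g_s,\pi).$$
Note that $\omega_B>0$ implies $g_s<\pi$. By telescoping, for every $x\in[0,r_L]\cup\{\infty\}$,
$$\sum_{\text{balls }(j,s)\text{ of }j:\ r_s<x}\omega_{(j,s)}=\min\{\pi,\ g(d(j,Z)/3),\ g(x)\}.\tag{6}$$

We define a dual value $\beta_B$ for each ball. For a facility $i$ and a level $s$, let
$$\mathrm{load}(i,s)=\sum_{B\ni i,\ \mathrm{level}(B)\le s}\beta_B .$$
The *nominal load* $\mathrm{nom}(i,s)$ is the same sum, except that balls in blocks earlier than the block of $s$ contribute $\omega_B$ instead of $\beta_B$.

For $s=0,1,\dots,L$ in turn, choose the values $\beta_B\ge0$ at level $s$ to minimize the strongly convex function
$$f=\frac12\sum_{B\text{ at level }s}(\omega_B-\beta_B)^2+\frac K2\sum_{i\in F}\big((\mathrm{nom}(i,s)-\lambda)^+\big)^2 .$$
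The optimality conditions are
$$\beta_B=\Big(\omega_B-K\sum_{i\in B}(\mathrm{nom}(i,s)-\lambda)^+\Big)^+ .\tag{7}$$
Because we use nominal loads, the duals in one block do not depend on the duals in any other block. Call $B$ *saturated* if $\beta_B=\omega_B$.

**Lemma 4.**

(a) *We have $0\le\beta_B\le\omega_B$ for every ball, and $\mathrm{load}(i,L)\le\lambda+\eta$ for every facility.*

(b) *Every unsaturated ball at level $s$ contains a facility $i$ with $\mathrm{nom}(i,s)>\lambda$.*

(c) *Each $\beta_B$ is a $\Lambda$-Lipschitz function of $(\lambda,\pi)$ in the maximum norm, and is computable in polynomial time.*

*Proof.* The bounds on $\beta_B$ and part (b) follow from (7). In particular $\mathrm{load}\le\mathrm{nom}$.

If $i$ has positive load, take a ball $B\ni i$ with $\beta_B>0$ at the highest possible level $s$. By (7), $K(\mathrm{nom}(i,s)-\lambda)<\omega_B\le7$. Hence $\mathrm{load}(i,L)=\mathrm{load}(i,s)\le\lambda+\eta$.

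For (c), suppose that $\lambda$, $\pi$, and the duals at earlier levels of the current block each change by at most $\delta$. Let $f'$ be the new objective. Each weight changes by at most $\delta$. With the level-$s$ variables held fixed, each $\mathrm{nom}(i,s)-\lambda$ changes by at most $(N+1)\delta$. So at every point, each coordinate of $\nabla f-\nabla f'$ has absolute value at most $\delta+KN(N+1)\delta\le3KN^2\delta$.

Let $\beta,\beta'$ be the two minimizers. Strong convexity and first-order optimality give
$$\|\beta'-\beta\|_2^2\le\langle\nabla f(\beta')-\nabla f(\beta),\,\beta'-\beta\rangle\le\langle\nabla f(\beta')-\nabla f'(\beta'),\,\beta'-\beta\rangle .$$
Thus $\|\beta'-\beta\|_2\le3KN^3\delta$. A block has at most $b$ levels, which gives the constant $\Lambda$.

Each minimization becomes a convex quadratic program after adding a variable for each positive part. Chains of dependent programs have length at most the constant $b$, so all bit lengths are polynomial. ∎

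Apply Lemma 4(a) to the balls that contain a facility of $O'$, and (6) with $x=d(j,O')$ to the other balls. This gives
$$\sum_B\beta_B\le(\lambda+\eta)|O'|+U'+\pi z.\tag{8}$$

### 3.2 Items and conflicts

An *item* is a pair $v=(i,s)$ of a facility and a level. Put
$$\varphi_v(\lambda,\pi)=\max\{\lambda-\mathrm{load}(i,s),\ g_s-\pi\}.$$
This function is $2N\Lambda$-Lipschitz. The item is *tight* if $\varphi_v\le0$.

Distinct items $(i,s)$ and $(i',s')$ *conflict* if $d(i,i')\le2\min(r_s,r_{s'})$. This relation does not depend on $(\lambda,\pi)$. A set of items is *independent* if no two of them conflict. We write $F(I)$ for the set of facilities of the items in $I$.

**Lemma 5.** *Let $V$ be a set of items containing all items tight at $(\lambda,\pi)$, and let $I$ be a maximal independent subset of $V$. Then:*

(a) *every $(i,s)\in V$ has $d(i,F(I))\le2r_s$;*

(b) *every ball $(j,s)$ that is unsaturated at $(\lambda,\pi)$ has $d(j,F(I))\le3r_s$.*

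*Proof.* Part (a) follows from maximality. We prove (b) by induction on $s$. An unsaturated ball has positive weight, so $g_s<\pi$. By Lemma 4(b), it contains some $i$ with $\mathrm{nom}(i,s)>\lambda$. It suffices to show $d(i,F(I))\le2r_s$.

If all balls of earlier blocks that contain $i$ are saturated, then $\mathrm{load}(i,s)=\mathrm{nom}(i,s)$. So $(i,s)$ is tight and (a) applies. Otherwise $i$ lies in an unsaturated ball $(j',s')$ of an earlier block. By induction and (1), $d(i,F(I))\le r_{s'}+3r_{s'}\le2r_s$. ∎

### 3.3 A grid on which one item changes at a time

Let $\xi=\eta/(2N^2\Lambda)$, so that $1/\xi$ is a polynomially bounded integer. The *grid* consists of the points $P=(x\xi,y\xi)\in[0,3]\times[0,7]$ with $x,y$ integers.

Give the items distinct labels $t(v)\in\{0,\dots,N-1\}$. Let $[x]_t$ be the largest integer in $[0,x]$ that is either $0$ or congruent to $t$ modulo $N$. Define
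$$V(P)=\big\{v:\ \varphi_v\big(\xi[x]_{t(v)},\ \xi[y]_{t(v)}\big)\le\eta\big\}.$$
Suppose $P,P'$ are grid points with $\|P-P'\|_\infty\le\xi$, possibly equal. Every evaluation point in the definition of $V(P)$ is within $N\xi$ of $P'$. Since $2N\Lambda\cdot N\xi=\eta$,
$$\{v:\varphi_v(P')\le0\}\ \subseteq\ V(P)\ \subseteq\ \{v:\varphi_v(P')\le2\eta\}.\tag{9}$$

Next we add one diagonal to each grid square, so that in the resulting triangulation
$$|V(P)\setminus V(P')|\le1\quad\text{for every ordered pair of adjacent points }P,P'.\tag{10}$$
To see that this is possible, note that $[x]_t\ne[x-1]_t$ only if $t\equiv x\pmod N$. So in a given square, at most one item $v$ changes membership along the two horizontal sides, and at most one item $v'$ along the two vertical sides. Suppose a diagonal $PP'$ violates (10). Then $V(P)=V(P')\cup\{v,v'\}$, and the other two corners carry $V(P')\cup\{v\}$ and $V(P')\cup\{v'\}$. The other diagonal therefore satisfies (10).

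### 3.4 Coloring the grid

Call a client *idle* at $P=(\lambda,\pi)$ if the duals of those of its balls that contain no facility of $F(V(P))$ sum to $\pi$. By (6), the total weight of the balls of $j$ is $\min\{\pi,g(d(j,Z)/3)\}$. So a client $j$ that is not idle satisfies at least one of the following:

- (N1) $g(d(j,Z)/3)<\pi$;
- (N2) $j$ has an unsaturated ball;
- (N3) $j$ has a ball of positive weight that contains a facility of $F(V(P))$.

Color $P$ *black* if more than $z$ clients are idle at $P$, and *white* otherwise.

When $\pi=0$, all $n>z$ clients are idle, so the bottom side of the grid is black.

When $\pi=7$, no client is idle, so the top side is white. Indeed, if $Z\ne\emptyset$, the balls of a client weigh at most 3 in total. If $Z=\emptyset$, the ball $(j,L)$ has weight at least 4 and contains every facility, so it is unsaturated by Lemma 4(a).

**Lemma 6.** *Let $P=(\lambda,\pi)$ be black and adjacent to a white point $P'=(\lambda',\pi')$. Let $I$ be a maximal independent subset of $V(P)$, and let $S=F(I)\cup F(V(P')\setminus V(P))$. Then $|S|\le|I|+1$ and*
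$$\mathrm{cost}(Z\cup S)\le U'+\lambda(k'-|I|)+\varepsilon .$$

*Proof.* The size bound follows from (10). By (9), Lemma 5 applies to $V(P)$ and $I$ both at $P$ and at $P'$. Put $c_j=g(d(j,Z\cup S)/3)$.

*Step 1: at least $m$ clients have $c_j\le\pi+2\eta$.* At least $m$ clients are not idle at $P'$. Let $j$ be one of them, and note that $\pi'\le\pi+\eta$.

In case (N1), $c_j<\pi'$. In case (N2), with unsaturated ball $(j,s)$, Lemma 5(b) gives $c_j\le g_s<\pi'$.

In case (N3), there are a ball $(j,s)$ with $g_s<\pi'$ and an item $(i,s')\in V(P')$ with $d(i,j)\le r_s$. By (9), $g_{s'}\le\pi+2\eta$. Either $i\in S$ or the item lies in $V(P)$, so $d(i,S)\le2r_{s'}$. Hence $d(j,S)\le3\max(r_s,r_{s'})$ and $c_j\le\pi+2\eta$.

*Step 2: the dual bound at $P$.* Let $u_j$ be the sum of the duals at $P$ over the balls of $j$ that contain no facility of $F(I)$. A ball $(j,s)$ with $d(j,S)>3r_s$ is counted in $u_j$, and it is saturated by Lemma 5(b). So (6) gives $\min(c_j,\pi)\le u_j$.

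No ball is counted in the loads of two items $(i,s),(i',s')\in I$. Such a ball would have radius at most $\min(r_s,r_{s'})$, and the items would conflict. By (9), each item of $I$ has load at least $\lambda-2\eta$. With (8), this yields
$$\sum_ju_j\le\sum_B\beta_B-(\lambda-2\eta)|I|\le U'+\pi z+\lambda(k'-|I|)+3N\eta .$$

A client that is idle at $P$ has $u_j=\pi$. Discard $z$ such clients. It follows that the $m$ smallest values of $\min(c_j,\pi)$ sum to at most $U'+\lambda(k'-|I|)+3N\eta$. By Step 1, each of the $m$ smallest values $c_j$ exceeds $\min(c_j,\pi)$ by at most $2\eta$. The lemma follows because $5N\eta=\varepsilon$. ∎

### 3.5 Proof of Proposition 3

Form a graph whose nodes are the bichromatic edges of the triangulation, joining two nodes when they lie in a common triangle. Each triangle has zero or two bichromatic edges. So interior edges have degree 2 and boundary edges have degree 1.

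The top and bottom sides have no bichromatic edges, and the side $\lambda=0$ has an odd number of them. Hence there is a path $e_0,\dots,e_T$ with $e_0$ on the side $\lambda=0$ and $e_T$ on the side $\lambda=3$. The grid has polynomial size, so we can find such a path.

Let $P_t$ be the black end of $e_t$. Consecutive points $P_t$ are equal or adjacent. Let $I_0$ be a maximal independent subset of $V(P_0)$. For $t\ge1$, extend $I_{t-1}\cap V(P_t)$ to a maximal independent subset $I_t$ of $V(P_t)$. By (10),
$$|I_t|\ge|I_{t-1}|-1 .$$

At $e_T$, Lemma 6 gives $0\le U'+3(k'-|I_T|)+\varepsilon$. Since $U'+\varepsilon<3$, we have $|I_T|\le k'$.

Take the first $t$ with $|I_t|\le k'$. Either $t=0$ and $\lambda=0$, or $|I_t|=k'$. In both cases $\lambda(k'-|I_t|)=0$, and Lemma 6 at $e_t$ gives the required set $S$. ∎

## 4. Removing the extra facility

Call the instance *reducible* if there are $Z,O'\subseteq F$ with
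$$|Z|\le8,\qquad |Z|+|O'|\le k-1,\qquad \mathrm{mix}(Z,O')\le1+\varepsilon .$$
In that case we guess $Z$ and apply Proposition 3 with $k'=k-1-|Z|$. This gives at most $k$ facilities and cost at most $1+2\varepsilon$.

From now on assume that the instance is **not reducible**. We give a second algorithm for this case. Running both algorithms proves Theorem 2.

### 4.1 Structure of the reference solution

Fix $O$ as in Theorem 2. Fix a set $M$ of $m$ clients with $\sum_{j\in M}g(d_j)\le1$, where $d_j=d(j,O)$. In this section, *centers* are the members of $O$ and *outliers* are the clients outside $M$.

Assign each client of $M$ to a nearest center. Let $T_a$ be the cluster of center $a$, and let $n_a=|T_a|$. Delete centers with empty clusters. Put
$$\nu=\min_an_a,\qquad \kappa=\frac{16}{\varepsilon},\qquad\theta=\frac{\varepsilon}{4\kappa}.$$

For $h\ge1$, let $\tau_h$ be the largest ladder radius with $g(\tau_h)\le2\theta/h$. It is nonincreasing in $h$. Every distance $x>\tau_h$ has $g(x)>2\theta/h$.

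A facility $i$ *absorbs* a center $a$ if $d(i,a)\le2\tau_{n_a}$. Every center absorbs itself. If $i$ absorbs $a$ and $j\in T_a$, then $d(j,i)\le3\max(d_j,\tau_{n_a})$, so
$$g(d(j,i)/3)\le g(d_j)+2\theta/n_a .\tag{11}$$
Thus replacing $a$ by a facility of $Z$ that absorbs it adds at most $2\theta$ to the cost.

**Lemma 7.** *No facility absorbs two centers.*

*Proof.* If $i$ absorbs distinct centers $a$ and $a'$, then $\mathrm{mix}(\{i\},O\setminus\{a,a'\})\le1+4\theta\le1+\varepsilon$. The instance would be reducible. ∎

For a ladder radius $r$, an *$r$-reserve* is a family of triples $(a,i_a,Y_a)$ such that:

- the centers $a$ are distinct, and facility $i_a$ absorbs $a$;
- the sets $Y_a$ are pairwise disjoint, and $Y_a$ consists of $\lceil\nu/8\rceil$ outliers within distance $3r$ of $i_a$.

Call $r$ *rich* if there is an $r$-reserve with $\kappa$ triples.

**Lemma 8.** *Every rich radius $r$ has $g(r)>\varepsilon/(2\nu)$.*

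*Proof.* Suppose not. Choose a center $a_0$ with $n_{a_0}=\nu$, and eight triples of the reserve with $a\ne a_0$. Let $Z$ consist of their facilities $i_a$. Obtain $O'$ from $O$ by removing their eight centers and $a_0$. Serve $\nu$ outliers from these triples in place of $T_{a_0}$. Then $\mathrm{mix}(Z,O')\le1+16\theta+\nu g(r)\le1+\varepsilon$, so the instance is reducible. ∎

By Lemma 8, $\tau_\nu$ is not rich. Let $R$ be the largest ladder radius that is not rich. Then
$$\tau_h\le R\quad\text{for all }h\ge\nu .$$
We fix two reserves.

**The upper reserve.** Call $j\in M$ *far* if $d_j>R$. If $R=r_L$, there are no far clients, and we put $A^+=\emptyset$. Otherwise the next radius $R^+$ is rich. Fix an $R^+$-reserve with $\kappa$ triples, and let $A^+$ be its set of centers. Each far client has $g(d_j)\ge g(R^+)>\varepsilon/(2\nu)$. So there are fewer than $2\nu/\varepsilon=\kappa\nu/8$ far clients, and this reserve has enough outliers to replace them all.

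**The lower reserve.** Fix an inclusion-maximal $R$-reserve. It has fewer than $\kappa$ triples. Let $A^-$ be its set of centers and $Y$ the union of its outlier sets, so $|Y|\le\kappa\nu$. Call the outliers outside $Y$ *fresh*. Maximality gives:

> **(★)** A facility that absorbs a center outside $A^-$ has fewer than $\nu/8$ fresh outliers within distance $3R$.

### 4.2 Finding groups of candidate facilities

The following procedure refers to the unknown solution. Lemma 10 shows that a constant number of guesses suffices to run it.

Call a center $a$ *heavy* if $\sum_{j\in T_a}g(d_j)>\theta$. Initially, let $A$ consist of $A^+$, $A^-$ and the heavy centers, and *mark* the facilities in $A$.

Run stages $h=n,n-1,\dots,\nu$. In stage $h$, a client is *live* if it is farther than $\tau_h$ from every currently marked facility. A client $j$ is *bad* if $j\in Y$, or if $j\in M$ and $d_j>\tau_h$.

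While some facility has at least $h/2$ live clients within distance $\tau_h$, perform a *step*. Let $i$ be the first such facility in a fixed order, and let $Q$ be the set of all live clients within $\tau_h$ of $i$.

- **Exceptional step:** at least $|Q|/4$ clients of $Q$ are bad. If $i$ absorbs an unmarked center, add that center to $A$ and mark it. Then mark $i$.
- **Regular step:** otherwise. Create the *group* $G$ of all facilities that are within $\tau_h$ of more than half of the clients in $Q$. Set $\rho_G=\tau_h$ and mark all of $G$.

Every step marks $i$, and $\tau_h$ never decreases during the procedure. So the sets $Q$ of different steps are disjoint, and there are at most $n$ steps. Any two members of a group $G$ are within $\rho_G$ of a common client, so $G$ has diameter at most $2\rho_G$.

**Lemma 9.** *The groups can be divided into two types.*

- *A **real** group $G$ contains a center $a(G)$ with $\rho_G\le\tau_{n_{a(G)}}$. Hence all its members absorb $a(G)$.*
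- *In a **decoy** group, every member has at least $\nu/8$ fresh outliers within distance $R$.*

*At the end, $G\mapsto a(G)$ is a bijection from the real groups to $O\setminus A$.*

*Proof.* We classify each group when it is created, and maintain three invariants.

1. Every center absorbed by a marked facility is marked.
2. The marked centers are exactly the members of $A$ and the centers $a(G)$, and these are all distinct.
3. During stage $h$, every unmarked center $a$ has $n_a\le h$.

By Lemma 7, the invariants hold initially and are preserved by exceptional steps. Now consider a regular step in stage $h$. Note that $|Q|/4\ge h/8\ge\nu/8$.

*Case 1: $Q$ contains a client $j$ of some cluster $T_a$ with $d_j\le\tau_h$.* Since $j$ is live, $a$ is unmarked. So $a\notin A^-$, and $\tau_h\le\tau_{n_a}$ by invariant 3. As $d(i,a)\le2\tau_h$, facility $i$ absorbs $a$. By Lemma 7, the center $a$ is the same for all such clients $j$.

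Fewer than $|Q|/4$ clients of $Q$ are bad. By (★), fewer than $|Q|/4$ are fresh outliers. The remaining clients form more than half of $Q$, and they lie in $T_a$ within $\tau_h$ of $a$. Hence $a\in G$, and $G$ is real with $a(G)=a$. By Lemma 7 its members absorb no other center. In particular, $G$ contains no other center. The invariants are preserved.

*Case 2: there is no such client.* Then every client of $Q$ is bad or a fresh outlier. Each member of $G$ has more than $|Q|/2-|Q|/4\ge\nu/8$ fresh outliers within $\tau_h\le R$, so $G$ is a decoy. By (★), its members can absorb only centers of $A^-$, which are already marked. In particular, no new center is marked. The invariants are preserved.

It remains to show that no center $a$ with $n_a=h$ is unmarked when stage $h$ ends. Such a center is not heavy, so at least $h/2$ clients of $T_a$ have $d_j\le\tau_h$. A marked facility within $\tau_h$ of one of these clients would absorb $a$, contrary to invariant 1. So these clients are all live, and the stage could not have ended.

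This proves invariant 3 for the next stage. It also shows that all centers are marked after stage $\nu$, so invariant 2 gives the bijection. ∎

Obtain $Z$ from the final set $A$ by replacing each $a\in A^+$ with its facility $i_a$ from the upper reserve. Then $|Z|\le|A|$.

**Lemma 10.** *The groups, their radii and $Z$ can be computed in polynomial time from $O(1/\varepsilon^2)$ guessed integers of polynomial magnitude.*

*Proof.* Give each client of $Y$ mass $1/\nu$, and each $j\in M$ mass $g(d_j)/(2\theta)$. The total mass is at most $\kappa+1/(2\theta)$. A client that is bad in stage $h$ has mass at least $1/h$. So the set $Q$ of an exceptional step has mass at least $1/8$. These sets are disjoint, so there are at most $8\kappa+4/\theta=O(1/\varepsilon^2)$ exceptional steps.

The initial set $A$ has at most $2\kappa+1/\theta$ members. We guess $\nu$, the initial set $A$, the indices of the exceptional steps, the center (if any) added in each of them, and $Z$. The rest of the procedure uses only the input. ∎

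The algorithm does not know which groups are real. A dynamic program makes that choice.

### 4.3 Choosing facilities from the groups

For each client $j$, fix an *owner*: a group $G$ that minimizes
$$D(j,G)=\max\{d(j,G),\ \rho_G\}.$$

A *selection* chooses at most one facility from each group, at most $k-|Z|$ facilities in total, and exactly $m$ clients. A chosen client $j$ pays $g(d(j,Z\cup S_j)/3)$, where $S_j$ is the empty or singleton set chosen from its owner. If there are no groups, every $S_j$ is empty and we output $Z$.

The chosen facilities together with $Z$ form a set of size at most $k$, whose cost is at most the total payment.

A selection of minimum total payment can be found in polynomial time. The owners partition the clients, and each payment depends only on the choice made in the client's owner. So we process the groups one at a time, and store the minimum payment for each pair (number of facilities, number of clients). Within a group we try each facility, or none, and each number of its clients, taking the cheapest ones.

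**Lemma 11.** *Some selection has total payment at most $1+\varepsilon/2$.*

*Proof.* Choose $a(G)$ from each real group and nothing from the decoys. This uses $|O\setminus A|\le k-|Z|$ facilities.

Choose the clients of $M$, but replace each far client $j$ by a distinct outlier of the upper reserve. That outlier is within $3R^+$ of $Z$, so it pays at most $g(R^+)\le g(d_j)$.

Now let $j\in T_a$ with $d_j\le R$. If $a\in A\setminus A^+$, then $a\in Z$ and $j$ pays at most $g(d_j)$. If $a\in A^+$, then $j$ pays at most $g(d_j)+2\theta/n_a$ by (11).

Otherwise $a=a(G)$ for a real group $G$. We show that $j$ pays at most $g(d_j)$. This is clear if $G$ owns $j$. Suppose instead that its owner is $G'\ne G$, and let $i'$ be a member of $G'$ nearest to $j$. Then
$$\max\{d(j,i'),\ \rho_{G'}\}=D(j,G')\le D(j,G)\le\max\{d_j,\rho_G\}\le R.\tag{12}$$

In particular $d(a,i')\le2R$. If $G'$ were a decoy, $a$ would have at least $\nu/8$ fresh outliers within $3R$. This contradicts (★), since $a$ absorbs itself and $a\notin A^-$. So $G'$ is real.

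If $d_j\le\rho_G$, then (12) gives $d(a,i')\le2\rho_G\le2\tau_{n_a}$. Then $i'$ absorbs both $a$ and $a(G')$, contrary to Lemma 7. Therefore $d_j>\rho_G$, and (12) gives
$$d(j,a(G'))\le d(j,i')+2\rho_{G'}\le3d_j .$$
So $j$ pays at most $g(d_j)$.

The total payment is at most $\sum_{j\in M}g(d_j)+2\theta|A^+|\le1+2\theta\kappa=1+\varepsilon/2$. ∎

Thus on an instance that is not reducible, the second algorithm finds at most $k$ facilities of cost at most $1+\varepsilon/2$. This completes the proof of Theorem 2, and hence of Theorem 1. ∎
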